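\documentclass[10pt,a4paper,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\bx}{\mathbf{x}}

\begin{document}

\begin{center}
{\bf\large Isoperimetric partitions of weighted hyperbolic space and of the Euclidean ball}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove a multi-bubble theorem in hyperbolic space for a class of radial densities. It implies that standard partitions of the Euclidean $n$-ball into at most $n$ cells of arbitrary volumes have least perimeter.
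\end{abstract}

\section{Introduction}

Fix $n\geq2$ and put $m:=n-1$. We model hyperbolic space $\Hy^n$ on the open unit ball $U\subset\R^n$ with line element $\zeta|dx|$, where $\zeta:=2/(1-|x|^2)$. The function $\ell:=\zeta-1$ is the hyperbolic cosine of the distance to the origin. A smooth function $w:[1,\infty)\to(0,\infty)$ with $w'<0$ determines densities
\begin{equation}\label{dens}
f:=-\zeta^nw'(\ell),\qquad g:=\zeta^mw(\ell)
\end{equation}
on $U$. Thus hyperbolic volume is weighted by $-w'$ and hyperbolic area by $w$. For a partition $E=(E_1,\dots,E_q)$ of $U$ into sets of locally finite perimeter put
\[
V(E):=\Big(\int_{E_i}f\,dx\Big)_{i=1}^q,\qquad P(E):=\frac12\sum_i\int_Ug\,d|D\chi_{E_i}|.
\]
Given positive numbers $v=(v_1,\dots,v_q)$ with sum $\int_Uf\,dx$, we consider the problem
\begin{equation}\label{prob}
\inf\{P(E):V(E)=v\}.
\end{equation}
Partitions that agree up to null sets are identified.

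For $2\leq q\leq n+1$, the Voronoi cones of the $q$ vertices of a centred regular simplex partition $U$. An image of this partition under a hyperbolic isometry is called \emph{standard}. In Euclidean terms, its interfaces are pieces of spheres or hyperplanes orthogonal to $\partial U$, and they meet in threes at $120^\circ$.

Put $p:=-w'/w$ and $\varrho:=p'/p$. We call $w$ \emph{admissible} if $0<\inf p\leq\sup p<\infty$ and there is $t\in[0,1]$ such that
\begin{equation}\label{adm}
m(1-t^2-\Lambda\varrho)^2<4(\Lambda p-mt^2)\quad\text{for }\ell>1,\qquad\text{where }\Lambda:=(1+t^2)\ell+2t.
\end{equation}

\begin{theorem}\label{A}
Let $w$ be admissible and $2\leq q\leq n$. For every $v$ there is a standard partition with volumes $v$, unique up to the action of $O(n)$. The minimisers of (\ref{prob}) are exactly these partitions.
\end{theorem}

The choice $w=(\ell+1)^{-m}$ gives $g=1$ and $f=m$, so the unweighted Euclidean ball is a problem of type (\ref{prob}). This $w$ is a limit of admissible functions, which leads to our main application.

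\begin{theorem}\label{B}
Let $K$ be a Euclidean $n$-ball, or a geodesic ball in $\mathbb{S}^n$ no larger than a hemisphere, identified with $U$ by a conformal map taking its centre to $0$. Let $2\leq q\leq n$. Any $q$ positive volumes that add up to the volume of $K$ are realised by a standard partition. Every standard partition has least perimeter in the interior of $K$ among all partitions with the same volumes.
\end{theorem}

For example, this gives the least-area way to divide a ball in $\R^3$ into three parts of any prescribed volumes. Another case of interest is $w=e^{-\beta\ell}$. Here volume and area carry proportional densities, and $e^{-\beta\ell}$ is a hyperbolic analogue of the Gaussian.

\begin{theorem}\label{C}
The conclusions of Theorem \ref{A} hold for $w=e^{-\beta\ell}$ if $\beta\geq(n-1)/4$ and $2\leq q\leq n$. If $\beta\geq2n$ they hold in the whole range $2\leq q\leq n+1$.
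\end{theorem}

McGillivray \cite{McG} studied the disc with a pair of radial densities. He showed that centred discs are isoperimetric in $\Hy^2$ with a non-decreasing log-convex radial density. The Euclidean theorem is due to Chambers \cite{Ch}, and Silini \cite{Si} treated $\Hy^n$. These results concern one set and increasing densities. Our densities decrease and there are several cells. Already for $q=2$, Theorem \ref{C} says that hyperbolic half-spaces are isoperimetric.

For the Euclidean ball, the case $q=2$ is classical \cite{BS}, and the stable solutions were classified by Wang and Xia \cite{WX}. Ca\~nete and Ritor\'e \cite{CR} solved the case $q=3$, $n=2$. As far as we know, no case with $q\geq3$ and $n\geq3$ had been settled. Milman and Neeman proved the multi-bubble conjecture in Gauss space \cite{MN1}, and for up to five bubbles in $\R^n$ and $\mathbb{S}^n$ \cite{MN2,MN3}; see the survey \cite{Mi}. The remaining cases in $\R^n$ and $\mathbb{S}^n$ are treated in the recent preprints \cite{W1,D1,D2,D3}. They yield the hemisphere by reflection, but no other case of Theorem \ref{B}, and we do not use them. In unweighted hyperbolic space the double bubble is treated in \cite{W1} and the planar triple bubble in \cite{W2}.

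Three things are not proved here. Theorem \ref{B} does not assert uniqueness. It does not cover $q=n+1$. Finally, our densities do not include the multi-bubble problem in unweighted $\Hy^n$.

The overall plan follows Milman and Neeman. From \cite{MN2} we take the idea of testing a reflection-symmetric minimiser with odd functions, and the route from there to connected convex cells. From \cite{MN3} we take the idea of deforming such a partition towards a standard one. Section 2 collects background. In Section 3 a suitable combination of test functions shows that the interfaces are totally geodesic; this is where (\ref{adm}) enters. Section 4 shows that the cells are convex polyhedra, and Section 5 studies their perturbations. In Section 6 we rule out junctions that are not simplicial. This cannot be done locally, because some such cones are area-minimising \cite{Br}. Instead we tilt the whole partition in a direction in which it is invariant, and show that the new interfaces that open up save area. Section 7 completes the proofs.

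\section{Some preliminaries}

Until Section 7, $w$ is admissible and $2\leq q\leq n$. Then $w$ decays exponentially in $\ell$, and $\varrho$ is bounded by (\ref{adm}). All metric notions are hyperbolic unless stated otherwise.

\smallskip\noindent{\em Linear functions.} We also view $\Hy^n$ as the hyperboloid $\{(\ell,\bx):\ell=\sqrt{1+|\bx|^2}\}$. A \emph{linear function} has the form $h=\langle c,\bx\rangle-\lambda\ell$. With $[h,h']:=\langle c,c'\rangle-\lambda\lambda'$ we have
\begin{equation}\label{lin}
\nabla^2h=h\,\mathrm{Id},\qquad\langle\nabla h,\nabla h'\rangle=[h,h']+hh'.
\end{equation}
The Klein coordinate $y:=\bx/\ell$ ranges over the open unit ball $B$, and $h/\ell=\langle c,y\rangle-\lambda$.

A double subscript denotes a difference, as in $h_{ij}=h_i-h_j$. A partition is \emph{polyhedral} if its cells are non-empty and given by $E_i=\{h_i>h_j\text{ for all }j\neq i\}$ with $h_i=\langle c_i,\bx\rangle-\lambda_i\ell$. We then put
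\[
\sigma_{ij}^2:=[h_{ij},h_{ij}]=|c_{ij}|^2-\lambda_{ij}^2.
\]
By Witt's theorem, the standard partitions are those that can be written in this way with all $\sigma_{ij}=1$.

\smallskip\noindent{\em Regularity and stability.} Multiplying the line element by $p$ gives a complete metric. In this metric both $V$ and $P$ come from the single smooth density $wp^{-m}$, which has finite mass. So the theory of minimising clusters in weighted manifolds applies. It is due to Almgren, Taylor, White, and Colombo, Edelen and Spolaor, and we use it in the form presented in \cite{MN1} and \cite[Section 2]{MN2}.

\begin{theorem}\label{reg}
Problem (\ref{prob}) has a minimiser. Any minimiser $E$ may be taken to have open cells, and $\Sigma:=\bigcup\partial E_i$ then has the following properties.
\begin{itemize}
\item[(i)] $\Sigma$ is the closure of the union of the interfaces $\Sigma_{ij}$. These are smooth hypersurfaces near which only $E_i$ and $E_j$ are present. Locally uniformly, the area of $\Sigma$ in a ball of radius $r$ is $O(r^m)$.
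\item[(ii)] There are closed sets $S'\subset S\subset\Sigma$ such that $S$ has $\sigma$-finite $\cH^{n-3}$-measure and $\dim S'\leq n-4$. A point of $\Sigma\setminus S$ lies either on an interface or on a \emph{triple junction}, an $(n-2)$-manifold along which three interfaces meet smoothly at $120^\circ$. Near a point of $S\setminus S'$, $\Sigma$ is $C^1$-diffeomorphic to the product of $\R^{n-3}$ with the cone over the edges of a regular tetrahedron.
\end{itemize}
\end{theorem}

On $\Sigma_{ij}$ let $\nu$ be the unit normal pointing out of $E_i$, let $\II=\nabla\nu$ and $H=\mathrm{tr}\,\II$, and write $h_\nu$ for a normal derivative. In this section and the next, $\nabla$ and $\Delta$ applied along $\Sigma$ are tangential. Stationarity says that $H-p\ell_\nu$ is a constant multiple of $p$ on each interface:
\begin{equation}\label{EL}
H=p\,(\ell_\nu+\mathrm{const}).
\end{equation}
A normal variation with speed $u$ changes $H$ by $-\Delta u-(|\II|^2-m)u$ and changes $\ell_\nu$ by $\ell u-\langle\nabla\ell,\nabla u\rangle$. So the linearisation of (\ref{EL}) is $-\cL u$, where
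\[
\cL:=\mathscr{D}+\mathscr{V},\qquad\mathscr{D}u:=\Delta u-p\langle\nabla\ell,\nabla u\rangle,\qquad\mathscr{V}:=|\II|^2-m+p\ell+\varrho H\ell_\nu.
\]
A \emph{test function} is a family of Lipschitz functions $u_{ij}=-u_{ji}$ on the interfaces, with compact support in $\Hy^n\setminus S$, such that $u_{ij}+u_{jk}+u_{ki}=0$ on the triple junctions. The index form is
\[
Q(u):=\int_\Sigma(|\nabla u|^2-\mathscr{V}u^2)w-\sum_{i<j}\int_{\partial\Sigma_{ij}}\kappa_{ij}u_{ij}^2w.
\]
Here $\kappa_{ij}:=(\II_{ik}(\tau,\tau)+\II_{jk}(\tau,\tau))/\sqrt3$ on the junction with $E_k$, and $\tau$ denotes the outer conormal of the interface concerned. We need three standard facts (see \cite[Section 3]{HMRR} and \cite{MN1,MN2}).
\begin{itemize}
\item[(S1)] $Q(u)\geq0$ for each test function with $\sum_j\int_{\Sigma_{ij}}u_{ij}\,pw=0$ for all $i$.
\item[(S2)] On a triple junction the three conormals add up to zero, and so do the three coefficients $\kappa_{ij}$.
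\item[(S3)] If $u$ is the normal component of a conformal vector field, then $\partial_\tau u_{ij}-\kappa_{ij}u_{ij}$ has the same value for the three cyclically ordered pairs at a triple junction.
\end{itemize}

\begin{lemma}\label{cut}
For a minimiser, $\int_\Sigma\ell^kw<\infty$ for every $k$. There are Lipschitz functions $0\leq\chi_j\leq1$ with compact support in $\Hy^n\setminus S$ such that $\chi_j\to1$ a.e.\ on $\Sigma$ and $\int_\Sigma|\nabla\chi_j|^2\ell^4w\to0$.
\end{lemma}

\noindent{\em Proof.} Assign the region $\{\ell>L\}$ to the cell $E_q$, and restore the volumes inside a fixed ball (cf.\ \cite[Chapter 29]{Ma}). By minimality, the perimeter of $E$ in $\{\ell>L\}$ is at most the weighted area of $\{\ell=L\}$ plus a constant times the weighted volume of $\{\ell>L\}$. Both decay exponentially in $L$. This gives the first claim and allows us to cut off at infinity. By Theorem \ref{reg}, $S$ has zero capacity in $\Sigma$, which allows us to cut off near $S$.\qed

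\section{The interfaces are totally geodesic}

\begin{proposition}\label{flat}
Let $N\in\R^n$ be a unit vector and $z:=\langle N,\bx\rangle$. If a minimiser $E$ is invariant under reflection in $\{z=0\}$, then $\II=0$ and $z_\nu=0$ on every interface.
\end{proposition}

\noindent{\em Proof.} For a linear function $h$, (\ref{lin}), (\ref{EL}) and the Codazzi equation give $\nabla h_\nu=\II\nabla h$ and
\[
\mathscr{D}h=mh-Hh_\nu-p\langle\nabla\ell,\nabla h\rangle,\qquad
\mathscr{D}h_\nu=Hh-|\II|^2h_\nu+\varrho H\langle\nabla\ell,\nabla h\rangle.
\]
Along $\Sigma$ we have $\langle\nabla\ell,\nabla z\rangle=\ell z-\ell_\nu z_\nu$ and $|\nabla\ell|^2=\ell^2-1-\ell_\nu^2$. Put
\[
b:=\ell z_\nu-z\ell_\nu,\qquad\Theta:=pz_\nu+\varrho Hz.
\]
Substituting $h=z$ and $h=\ell$ we obtain
\begin{equation}\label{jac}
\cL z=|\II|^2z-Hz_\nu+\ell_\nu\Theta,\qquad\cL z_\nu=\ell\Theta+Hz-mz_\nu,\qquad\cL b=\Theta.
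\end{equation}
The function $z_\nu$ is the normal component of the conformal field $\mathrm{grad}\,z$, and $b$ is the normal component of a Killing field. So (S3) applies to both. Moreover $z$, $z_\nu$ and $b$ are odd under the reflection and bounded in absolute value by $\ell$.

Let $\chi$ run through the cut-off functions of Lemma \ref{cut}, which we may take to be even. Odd test functions satisfy the constraint in (S1). For each vector $a$ in an orthonormal basis of $\R^q$, apply (S1) to $u_{ij}=a_{ij}\chi z/\sqrt2$, and add the results. The numbers $a_{ij}^2/2$ add up to $1$ for each pair, so the junction terms cancel by (S2). Integrating by parts, again with (S2), we get
\begin{equation}\label{t1}
\int_\Sigma\chi^2z\cL z\,w\leq\int_\Sigma z^2|\nabla\chi|^2w=o(1).
\end{equation}
By (\ref{EL}) and (\ref{jac}), $z\cL z-|\II|^2z^2$ is bounded by a constant times a power of $\ell$. Hence $\int_\Sigma|\II|^2z^2w<\infty$.

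Next take $t$ as in (\ref{adm}) and apply (S1) to $\chi u$ with $u:=b+tz_\nu$. By (S3),
\begin{equation}\label{t2}
\int_\Sigma\chi^2u\cL u\,w\leq\int_\Sigma u^2|\nabla\chi|^2w=o(1).
\end{equation}
Green's formula has no junction terms for the pair $b,z_\nu$, again by (S3). Thus
\[
\int_\Sigma\chi^2(b\cL z_\nu-z_\nu\cL b)w=-2\int_\Sigma\chi\langle\nabla\chi,b\nabla z_\nu-z_\nu\nabla b\rangle w.
\]
We compute $b\nabla z_\nu-z_\nu\nabla b=(z\II-z_\nu\mathrm{Id})(z_\nu\nabla\ell-\ell_\nu\nabla z)$, which has norm at most $C\ell^2(|z||\II|+|z_\nu|)$. So the right-hand side is $o(1)$ by the Cauchy--Schwarz inequality. We may therefore replace $b\cL z_\nu$ by $z_\nu\cL b$ in (\ref{t2}). Adding (\ref{t1}) gives $\int_\Sigma\chi^2\mathscr{R}w\leq o(1)$, where by (\ref{jac})
\begin{align*}
\mathscr{R}&:=z\cL z+b\Theta+2tz_\nu\Theta+t^2z_\nu\cL z_\nu\\
&=|\II|^2z^2-(1-t^2-\Lambda\varrho)Hzz_\nu+(\Lambda p-mt^2)z_\nu^2.
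\end{align*}
Since $|\II|^2\geq H^2/m$, condition (\ref{adm}) shows that $\mathscr{R}\geq0$, and that for $\ell>1$ equality holds only if $z\II=0$ and $z_\nu=0$. By Fatou's lemma $\mathscr{R}=0$ a.e. So $z_\nu=0$ on every interface. Then $\{z=0\}$ meets the interfaces transversally, and $\II=0$.\qed

\section{Convexity}

Two cells of a polyhedral partition are \emph{adjacent} if they share an interface. We call the partition \emph{normalised} if $\sigma_{ij}=1$ for all adjacent pairs.

\begin{proposition}\label{poly}
Every minimiser of (\ref{prob}) is a normalised polyhedral partition.
\end{proposition}

\noindent{\em Proof.} {\em Step 1: convex components.} Suppose first that $E$ is as in Proposition \ref{flat}. Near a point of an interface or of a triple junction, $E$ is given by the maximum of two or three linear functions whose differences satisfy $[h,h]=1$. For three functions this is the $120^\circ$ condition. These functions are unique up to adding a common linear function. Because $z_\nu=0$, they can be chosen with $c\perp N$.

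The set $\Hy^n\setminus S$ is simply connected, since $S$ is closed and $\cH^{n-2}(S)=0$. So the local maxima can be adjusted to form one function $\phi$ on $\Hy^n\setminus S$. On each component $R$ of $\Hy^n\setminus\Sigma$ it equals a linear function $h_R$ with $c_R\perp N$. In Klein coordinates $\phi/\ell$ is locally convex off $S$, and almost every segment misses $S$. Hence $\phi/\ell$ extends to a convex function on $B$, and $\phi=\sup_Rh_R$. The interior of the convex set $\{\phi=h_R\}$ meets no interface, so it equals $R$. In particular, in the Klein model the whole configuration is constant along chords parallel to $N$.

{\em Step 2: the cells are connected.} Now $\kappa_{ij}=0$, $\mathscr{V}=p\ell-m$ and $\cL z=0$. Also $\partial_\tau z=0$ on the junctions, because each conormal is a combination of normals. Let $a$ be a bounded function on the set of components, and put $u:=(a_R-a_{R'})|z|$ on the interface between $R$ and $R'$. By symmetry, $Q(\chi u)$ is unchanged when $|z|$ is replaced by $z$. So $Q(\chi u)=\int u^2|\nabla\chi|^2w\to0$.

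The form $Q$ and the constraints in (S1) are continuous for the norm $(\int(|\nabla u|^2+\ell u^2)w)^{1/2}$. Hence (S1) extends to the closure of the test functions in this norm. This closure contains $u$, and $Q(u)=0$.

If there were more than $q$ components, we could choose a non-constant $a$ for which $u$ satisfies the $q-1$ independent constraints. Then $u$ would minimise $Q$ under these constraints. So $\cL u$ would be a constant multiple of $p$ on each interface, and $u$ would be smooth there. But some interface has $a_R\neq a_{R'}$. It crosses $\{z=0\}$ by Step 1, and $u$ has a corner there. So there are exactly $q$ components, and $E$ is polyhedral and normalised.

{\em Step 3: general minimisers.} As $q-1\leq n-1$, the Borsuk--Ulam theorem gives $N$ such that $\{z=0\}$ bisects every cell. Let $E^\pm$ be the partitions obtained by reflecting the two halves of $E$. Both have volumes $v$, and
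\[
P(E)=\tfrac12\big(P(E^+)+P(E^-)\big)+(\text{perimeter of }E\text{ in }\{z=0\}).
\]
So $E^\pm$ are minimisers and have the same trace on $\{z=0\}$. By Step 1 each is determined by its trace. Hence $E=E^+=E^-$.\qed

\section{Perturbations of a polyhedral minimiser}

Throughout Sections 5 and 6, $E$ is a normalised polyhedral minimiser with parameters $(c,\lambda)$ and $c_q=0$. Constants may depend on $E$. We work in the Klein model. Let $P_i\subset\R^n$ be the closed polyhedron on which $\langle c_i,y\rangle-\lambda_i$ is maximal, and put $F_{ij}:=P_i\cap P_j$.

A non-adjacent pair is \emph{touching} if $F_{ij}$ meets $\overline B$. A touching pair is \emph{interior} if $F_{ij}$ meets $B$, and \emph{ideal} otherwise. After a small change of the parameters, only adjacent and touching pairs can share an interface.

\smallskip\noindent{\em Junction polytopes.} For $y\in\overline B$ let $I(y):=\{i:y\in P_i\}$. For $y\in B$ let $\Pi(y)$ be the convex hull of the gradients $u_i$ of the functions $h_i$, $i\in I(y)$, at the corresponding point of $\Hy^n$. By (\ref{lin}), $|u_i-u_j|=\sigma_{ij}$. In normal coordinates about this point, $E$ coincides locally with the normal fan of $\Pi(y)$.

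Each $u_i$ is a vertex of $\Pi(y)$, since $P_i$ is convex and has interior points. The edges of $\Pi(y)$ correspond to adjacent pairs, so they have length $1$. Each face of $\Pi(y)$ is congruent to some $\Pi(y')$. The dimension of $\Pi(y)$ is the codimension of the face of the partition through $y$. So Theorem \ref{reg}(ii) shows that junction polytopes of dimension at most $3$ are simplices.

If some junction polytope is not a simplex, let $d\geq4$ be the least dimension of such a polytope. In dimension $d$ all facets are regular simplices, and the following classification applies. Its relevance to soap-film cones was pointed out by Sullivan \cite{Su}.

\begin{theorem}[\cite{Bl,BB}]\label{blind}
A convex polytope of dimension $d\geq4$ whose facets are regular simplices is a regular simplex, a regular cross-polytope, a bipyramid over a simplex or, when $d=4$, the $600$-cell or the bipyramid over the icosahedron.
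\end{theorem}

With edges of length $1$, two non-adjacent vertices of one of these polytopes are at distance greater than $1$. The only exception is the pair of apices of the icosahedral bipyramid.

\begin{lemma}\label{ideal}
Every touching pair has $\sigma_{ij}>0$. If all junction polytopes are simplices, then every touching pair has $\sigma_{ij}>1$.
\end{lemma}

\noindent{\em Proof.} Interior pairs are distinct vertices of a junction polytope, and they do not exist if all these polytopes are simplices. So let $y\in F_{ij}\cap\partial B$. For $r\in I(y)$ let $u_r$ be the component of $c_r$ orthogonal to $y$. Since $\langle c_{rr'},y\rangle=\lambda_{rr'}$, we have $|u_r-u_{r'}|=\sigma_{rr'}$.

For $\xi\perp y$ and $\theta>0$, the point $y+\varepsilon(\xi-\theta y)$ lies in $B$ when $\varepsilon$ is small. The maximal indices there are those $r\in I(y)$ that maximise $\langle u_r,\xi\rangle-\theta\langle c_r,y\rangle$. These index sets are the cells of a regular subdivision of $\mathrm{conv}\{u_r\}$, and each cell is congruent to a junction polytope. Every $u_r$ is a vertex of the subdivision, because $P_r$ has interior points in $B$. This gives the first claim.

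Under the second hypothesis we have a triangulation of a convex polytope, of dimension $e$ say, by unit regular simplices. If $e\leq2$, the vertices lie in the integer or the triangular lattice, and vertices at distance $1$ are joined by an edge. If $e\geq3$, the dihedral angle $\arccos(1/e)$ exceeds $\pi/3$ and does not divide $2\pi$. So at most two simplices contain a given $(e-2)$-face. Each simplex therefore has at most one neighbour, and the polytope is a simplex or a bipyramid over a simplex. In every case non-adjacent vertices are at distance greater than $1$.\qed

\smallskip\noindent{\em Variation formulae.} For parameters near $(c,\lambda)$, the weighted volumes and the weighted areas of the interfaces are the Euclidean integrals
\begin{equation}\label{klein}
V_i=\int_{P_i}\alpha\,dy,\qquad A_{ij}=\frac{\sigma_{ij}}{|c_{ij}|}\int_{F_{ij}}w\ell^n\,d\cH^m,\qquad\text{where }\alpha:=pw\ell^{n+1}.
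\end{equation}
The weights, extended by zero outside $B$, are $C^1$ and vanish to infinite order at $\partial B$. If three polyhedra $P_i$ have a common point, their vectors $c_i$ are not collinear, for otherwise one of the cells would be empty. So the hyperplanes bounding a facet cut it transversally, and integrals such as those in (\ref{klein}) are Lipschitz functions of the parameters near $(c,\lambda)$.

Put $\phi:=\max_ih_i$ and
\[
J:=\sum_{i<j}\sigma_{ij}A_{ij}-\langle\lambda,V\rangle,\qquad\Xi:=\int_B\max_i(\langle c_i,y\rangle-\lambda_i)\,\alpha\,dy.
\]
The function $\Xi$ is convex in $\lambda$, with gradient $-V$. The first formula below is of Schl\"afli type; compare \cite{Cs}.

\begin{lemma}\label{var}
Along a $C^1$ path of parameters near $(c,\lambda)$ on which $\lambda$ is constant,
\[
\dot J=\sum_{i<j}\dot\sigma_{ij}A_{ij},\qquad\dot\Xi=\sum_{i<j}\sigma_{ij}\dot\sigma_{ij}\,a_{ij}.
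\]
Here the $a_{ij}$ are Lipschitz functions of the parameters and $0\leq a_{ij}\leq CA_{ij}$.
\end{lemma}

\noindent{\em Proof.} By (\ref{lin}), $\mathrm{div}(w\,\mathrm{grad}\,h_i)=(nw+\ell w')h_i+\lambda_iw'$. On $\Sigma_{ij}$ we have $\nu=-\mathrm{grad}\,h_{ij}/\sigma_{ij}$. The divergence theorem in each cell gives $J=-\int_{\Hy^n}(nw+\ell w')\phi$. Since $\dot\lambda=0$,
\[
\dot J=-\sum_i\int_{E_i}\mathrm{div}(w\,\mathrm{grad}\,\dot h_i)=\sum_{i<j}\frac{[\dot h_{ij},h_{ij}]}{\sigma_{ij}}A_{ij}.
\]
This is the first formula. Next put $\alpha_1:=\int_\ell^\infty p(s)w(s)s^{n-2}ds\leq Cw\ell^n$. Its Euclidean gradient is $-\alpha y$. Hence
\[
\dot\Xi=\sum_i\int_{P_i}\langle\dot c_i,y\rangle\alpha\,dy=\sum_{i<j}\frac{\langle\dot c_{ij},c_{ij}\rangle}{|c_{ij}|}\int_{F_{ij}}\alpha_1\,d\cH^m,
\]
and $\langle\dot c_{ij},c_{ij}\rangle=\sigma_{ij}\dot\sigma_{ij}$.\qed

\begin{lemma}\label{min}
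Let $E'$ have parameters $(c',\lambda)$ with $c'$ near $c$, and let primes refer to $E'$. Put $\delta V:=V(E')-V(E)$ and let $\varepsilon$ be the maximum of $|\sigma'_{ij}-1|$ over the adjacent pairs of $E$. Then
\[
J'-J-\sum_{i<j}(\sigma'_{ij}-1)A'_{ij}\geq-C|\delta V|\,(|\delta V|+\varepsilon).
\]
\end{lemma}

\noindent{\em Proof.} The left-hand side is the change in $P-\langle\lambda,V\rangle$. The adjacency graph of $E$ is connected. So we can restore the volumes of $E'$ by normal perturbations of size $O(|\delta V|)$, supported in fixed small patches of the interfaces of adjacent pairs. On such a patch $H=0$ and $\ell_\nu=-\lambda_{ij}/\sigma'_{ij}$, so the first variation of $P-\langle\lambda,V\rangle$ is $O(\varepsilon)$. The correction therefore changes this quantity by $O(\varepsilon|\delta V|+|\delta V|^2)$. Now use the minimality of $E$.\qed

\smallskip\noindent{\em New interfaces.} Let $\{i,j\}$ be an interior pair and let $e\geq d$ be the codimension of $F:=F_{ij}$. Along the relative interior of $F\cap B$ the junction polytope is a fixed polytope $\Pi=\mathrm{conv}\{u_r:r\in I\}\subset\R^e$. It has $(u_i+u_j)/2$ in its interior. For $a\in\R^I$ let $\cA_{ij}(a)$ be the $(e-1)$-dimensional volume of the bounded set
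\[
\Big\{\xi\in\R^e:\langle u_i,\xi\rangle+a_i=\langle u_j,\xi\rangle+a_j=\max_{r\in I}(\langle u_r,\xi\rangle+a_r)\Big\}.
\]
The function $\cA_{ij}$ is continuous and positively homogeneous of degree $e-1$. It is unchanged if an affine function of $u_r$ is added to $a_r$. Writing $\mathbf{e}_l$ for the coordinate vectors, $\cA_{ij}(\mathbf{e}_i)>0$ because $u_j$ is a vertex of $\Pi$.

\begin{lemma}\label{asy}
Change the parameters by $O(s)$, where $s\downarrow0$.
\begin{itemize}
\item[(i)] For an ideal pair, $A_{ij}=O(s^k)$ for every $k$. For an interior pair, $A_{ij}=O(s^{e-1})$.
\item[(ii)] If $h_r$ is changed to $h_r+s\eta_r+O(s^2)$, then for an interior pair
\[
s^{1-e}A_{ij}\to\int_{F\cap B}\cA_{ij}(\eta(x))\,w,
\]
where the integral is taken with respect to hyperbolic $(n-e)$-dimensional measure.
\end{itemize}
\end{lemma}

\noindent{\em Proof.} A point of the new interface violates the inequalities that define $F_{ij}$ by $O(s)$. By Hoffman's bound \cite{Ho}, it is within Euclidean distance $Cs$ of $F_{ij}$. For an ideal pair this forces $1-|y|\leq Cs$, where the weight is $O(s^k)$. For an interior pair the new interface is a convex subset of a hyperplane that tends to a hyperplane containing $F$. So its slices orthogonal to $F$ have measure $O(s^{e-1})$. This proves (i).

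The same bound shows that it is enough to prove (ii) over compact subsets of the relative interior of $F\cap B$. There only the indices in $I$ matter. At the point $\exp_x(s\xi)$, with $x\in F$ and $\xi$ normal to $F$, the perturbed differences are $s(\langle u_{rr'},\xi\rangle+\eta_{rr'}(x))+O(s^2)$. So the normal slice of the interface, magnified by $1/s$, has volume tending to $\cA_{ij}(\eta(x))$. Dominated convergence finishes the proof.\qed

\section{The junctions are simplicial}

\begin{proposition}\label{four}
Every junction polytope of dimension $4$ is a simplex.
\end{proposition}

\noindent{\em Proof.} Suppose not, so that $d=4$. As $q\leq n$, there is a unit vector $N$ orthogonal to all $c_i$. Put $z=\langle N,\bx\rangle$. Fix an index $l$ and replace $c_l$ by $c_l+sN$. This adds $s^2$ to $\sigma_{lj}^2$ for $j\neq l$ and leaves the other $\sigma_{ij}$ unchanged.

By Lemma \ref{var}, $\partial_s\Xi=s\sum_ja_{lj}$, whose Lipschitz constant in $\lambda$ is $O(s)$. Hence $\delta V=O(s^2)$, and the right-hand side in Lemma \ref{min} is $O(s^4)$. By Lemma \ref{var} the left-hand side is
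\begin{equation}\label{lhs}
\sum_{i<j}\Big(\int_0^s\dot\sigma_{ij}A_{ij}\,ds'-(\sigma_{ij}(s)-1)A_{ij}(s)\Big).
\end{equation}
Consider an adjacent pair. Two-dimensional junction polytopes are triangles, so each $(n-2)$-face of $F_{ij}$ that meets $B$ is cut out by exactly one further index. Thus $A_{ij}(s)$ is differentiable at $s=0$. It is an even function of $s$, so $A_{ij}(s)=A_{ij}(0)+o(s)$. The corresponding term in (\ref{lhs}) equals $\int_0^s\dot\sigma_{ij}(s')(A_{ij}(s')-A_{ij}(s))\,ds'=o(s^3)$.

For touching pairs we use Lemma \ref{asy} with $\eta=z\mathbf{e}_l$. Only interior pairs with $e=4$ contribute at order $s^3$. Divide by $s^3$, let $s\downarrow0$ and sum over $l$. Using the symmetry $z\mapsto-z$, we obtain
\begin{equation}\label{sum}
\sum_F\Gamma(\Pi_F)\int_{F\cap B\cap\{z>0\}}z^3w\leq0.
\end{equation}
Here $F$ runs over the faces of codimension $4$ whose junction polytope $\Pi_F$ is not a simplex, and
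\[
\Gamma(\Pi):=\sum_l\sum_{\{i,j\}}(\sigma_{ij}-1)\big(\cA_{ij}(\mathbf{e}_l)+\cA_{ij}(-\mathbf{e}_l)\big),
\]
with $l$ ranging over the vertices of $\Pi$ and $\{i,j\}$ over its non-adjacent pairs of vertices. The integrals in (\ref{sum}) are positive. So we reach a contradiction if we show that $\Gamma>0$ for each non-simplex in Theorem \ref{blind}. This is clear when all non-adjacent vertices are at distance greater than $1$.

It remains to treat the icosahedral bipyramid. Its twelve equatorial vertices lie on the sphere of radius $R=\sin(2\pi/5)=0.951\ldots$ in $\R^3$. Its apices are $(0,\pm\gamma)$ with $\gamma=\cos(2\pi/5)=0.309\ldots$. Only the pair of apices gives negative terms. For this pair, $\cA(a)$ is the volume of
\[
\{\xi\in\R^3:\langle u_r,\xi\rangle\leq\bar a-a_r\text{ for all equatorial }r\},
\]
where $\bar a$ is the mean of $a$ at the apices. If $l$ is an apex and $a=\mathbf{e}_l$, this is a regular dodecahedron of inradius $1/(2R)$. Its circumradius is less than $0.67$, so its volume is less than $1.3$. For every other choice $a=\pm\mathbf{e}_l$ the set is empty or a point, since the constraints from five antipodal pairs already confine it to $\{0\}$. The negative terms thus total less than $2(1-2\gamma)\cdot1.3<1$ in absolute value.

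Now let $l$ be equatorial, let $l'$ be its antipode and take $a=\mathbf{e}_l$. The set that defines $\cA_{ll'}(a)$ is given by $\langle u_l,\xi\rangle=-1/2$ and $\langle u_r,\xi\rangle\leq1/2$ for $r\neq l,l'$. The other ten equatorial vertices satisfy $|\langle u_r,u_l\rangle|=R^2/\sqrt5$, and their components orthogonal to $u_l$ have length $2R/\sqrt5$. So the set contains the product of a disc of radius $0.3$ with an interval of length $1/\gamma>3.2$, and its volume exceeds $0.9$. These twelve terms add up to more than $12(2R-1)\cdot0.9>9$. Hence $\Gamma>0$.\qed

\smallskip
For $t\in[0,1]$ define $c(t)$, up to the action of $O(n)$, by $c_q(t)=0$ and
\begin{equation}\label{path}
|c_{ij}(t)|^2=(1-t)|c_{ij}|^2+t(1+\lambda_{ij}^2).
\end{equation}
Let $E^t$ be given by the parameters $(c(t),\lambda)$. Then $\sigma_{ij}^2(t)=(1-t)\sigma_{ij}^2+t$, and $E^1$ is standard.

To see that $c(t)$ exists, consider the quadratic forms $M_0(\theta):=|\sum\theta_ic_i|^2$ and $M_1(\theta):=\frac12|\theta|^2+\langle\theta,\lambda\rangle^2$ on $\{\theta\in\R^q:\sum\theta_i=0\}$. This space has dimension less than $n$, and (\ref{path}) asks us to realise the non-negative form $(1-t)M_0+tM_1$ in $\R^n$. That form splits over $\ker M_0$ and its $M_1$-orthogonal complement. So for small $t$ we may take
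\begin{equation}\label{exp}
c_i(t)=c_i+\sqrt t\,k_i+O(t),
\end{equation}
where the $k_i$ are orthogonal to all $c_j$, and $\sum\theta_ik_i\neq0$ for every non-zero $\theta\in\ker M_0$.

\begin{proposition}\label{open}
For small $t>0$, $E^t$ is a minimiser with the same volumes as $E$, and every adjacent pair of $E^t$ is adjacent in $E$.
\end{proposition}

\noindent{\em Proof.} Call a touching pair \emph{good} if $\sigma_{ij}>1$ and \emph{bad} otherwise. Along the path, $\sigma_{ij}$ stays equal to $1$ for adjacent pairs, decreases for good pairs and does not decrease for bad pairs. Let $G(t)$ be the total area of the interfaces of good pairs in $E^t$. Let $D(t)$ be the supremum of the total area for bad pairs over all parameters $(c(t'),\lambda+\mu)$ with $t'\leq t$ and $|\mu|\leq\sqrt t$. We first show that
\begin{equation}\label{gr}
G(t)\leq CD(t)\quad\text{for small }t.
\end{equation}

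Write $\Xi_t(\mu)$ for the value of $\Xi$ at $(c(t),\lambda+\mu)$. The product $\sigma_{ij}\dot\sigma_{ij}=\frac12\partial_t|c_{ij}|^2$ does not depend on $\mu$. So Lemma \ref{var} gives
\[
\Xi_t(\mu)\leq\Xi_0(\mu)+CtD(t)\quad(|\mu|\leq\sqrt t),\qquad\Xi_t(0)\geq\Xi_0(0)-C\int_0^tG.
\]
Put $\delta:=tD(t)+\int_0^tG$. For small $t$ we have $\delta\leq t$ by Lemma \ref{asy}. Since $\Xi_t$ is convex and $\Xi_0$ has Lipschitz gradient,
\[
-\langle V(E^t),\mu\rangle\leq\Xi_t(\mu)-\Xi_t(0)\leq-\langle V(E),\mu\rangle+C|\mu|^2+C\delta.
\]
Optimising over $\mu$ gives
\begin{equation}\label{vol}
|V(E^t)-V(E)|^2\leq C\delta.
\end{equation}
Lemma \ref{var} also gives $J(t)-J(0)\leq CtD(t)$. Now apply Lemma \ref{min} with $\varepsilon=0$. The good pairs have $\sigma_{ij}(t)-1$ bounded below by a positive constant, so
\[
G(t)\leq CD(t)+C\int_0^tG.
\]
As $D$ is non-decreasing, Gronwall's lemma yields (\ref{gr}).

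Suppose that some junction polytope is not a simplex. Then $d\geq5$ by Proposition \ref{four}. By Theorem \ref{blind}, all interior pairs with $e=d$ are good. So Lemma \ref{asy}(i) with $s=\sqrt t$ gives $D(t)=O(s^d)$.

On the other hand, choose an interior pair $\{i,j\}$ with $e=d$, with face $F$ and index set $I$. Let $W$ be the span of the $c_r$. The face $F$ is invariant under $W^\perp$, so its relative interior contains a point $y_0\in B\cap W$. By (\ref{exp}), Lemma \ref{asy}(ii) applies with $\eta_r=\langle k_r,\bx\rangle$. At $y_0+\xi$, with $\xi\in W^\perp$ small, we have $\eta_r=\ell\langle k_r,\xi\rangle$.

The affine dependences among the $u_r$, $r\in I$, are the same as those among the $c_r$, and none of them annihilates the $k_r$. So for suitable $\xi$ the vector $(\eta_r)_{r\in I}$ is a positive multiple of $\mathbf{e}_i$ plus an affine function of $u_r$. The integral in Lemma \ref{asy}(ii) is therefore positive, and $G(t)\geq c_0s^{d-1}$ with $c_0>0$. This contradicts (\ref{gr}).

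Hence all junction polytopes are simplices, and there are no bad pairs by Lemma \ref{ideal}. So $D=0$, and then $G=0$ by (\ref{gr}). Thus $E^t$ has no new adjacent pairs. Finally $V(E^t)=V(E)$ by (\ref{vol}), and $J(t)=J(0)$ by Lemma \ref{var}. It follows that $P(E^t)=P(E)$.\qed

\section{Proof of Main Results}

\begin{lemma}\label{inj}
Let $2\leq q\leq n+1$, and let $w$ be admissible or equal to $(\ell+s)^{-m}$ with $s\in[0,1]$. Two standard partitions with the same volumes differ by an element of $O(n)$.
\end{lemma}

\noindent{\em Proof.} Up to $O(n)$, a standard partition is determined by $\lambda$ modulo constants, and every $\lambda$ occurs. The $h_{ij}$ span a space on which $[\cdot,\cdot]$ is positive definite. So there is a linear function $\psi=\ell-\langle b,\bx\rangle$ with $|b|<1$ and $[\psi,h_{ij}]=0$ for all $i,j$. Note that $\psi>0$.

Replacing $h_i$ by $h_i-\theta a_i\psi$ changes $\lambda$ to $\lambda+\theta a$ and changes each $\sigma_{ij}$ by $O(\theta^2)$. To first order this is therefore the standard family. For non-constant $a\in\R^q$ we find
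\[
\frac{d}{d\theta}\langle a,V\rangle=-\sum_{i<j}a_{ij}^2\int_{\Sigma_{ij}}\psi\,pw<0.
\]
Integrating along segments shows that $\lambda\mapsto V$ is injective modulo constants.\qed

\smallskip\noindent{\em Proof of Theorem \ref{A}.} Let $E$ be a minimiser. It is a normalised polyhedral partition by Proposition \ref{poly}. Consider the set of $T\in[0,1]$ with the following property: for all $t\leq T$, $E^t$ is a minimiser with volumes $v$ whose adjacent pairs are all adjacent in $E$.

This set is closed. Indeed, volumes are continuous along the path, perimeter is lower semi-continuous, and adjacency persists under small perturbations. Let $T$ be its maximum. Then $E^T$ is a normalised polyhedral minimiser, and the path (\ref{path}) starting from $E^T$ is a reparametrisation of the rest of the original path. So Proposition \ref{open} forces $T=1$.

In the standard partition $E^1$ all pairs are adjacent. Hence all pairs are adjacent in $E$. So all $\sigma_{ij}=1$ and $E$ is standard. Since minimisers exist, Lemma \ref{inj} gives the remaining assertions.\qed

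\smallskip\noindent{\em Proof of Theorem \ref{B}.} For $s\in[0,1]$ we have
\[
\frac{\zeta}{\ell+s}=\frac{2}{(1+s)+(1-s)|x|^2}.
\]
With this conformal factor, $U$ is the Euclidean unit ball if $s=1$, and the ball of radius $\arccos s$ in a round sphere, up to scale, if $s<1$. So the problem in $K$ is (\ref{prob}) with $w=(\ell+s)^{-m}$, up to constant factors.

For $\varepsilon>0$ put $w_\varepsilon:=we^{-\varepsilon\ell}$, for which $p=m/(\ell+s)+\varepsilon$. Choose $t\in[0,1]$ with $2t/(1+t^2)=s$, and put $\omega:=(\ell+s)p/m>1$. Then $\Lambda p=m(1+t^2)\omega$ and $-\Lambda\varrho=(1+t^2)/\omega$. So the left-hand side of (\ref{adm}) is less than $4m$ and the right-hand side is greater than $4m$. Thus $w_\varepsilon$ is admissible.

Its densities (\ref{dens}) satisfy $g_\varepsilon\uparrow g$ locally uniformly, and $f_\varepsilon\to f$ in $L^1(U)$. For the latter, note that the additional term $\varepsilon\zeta^nw_\varepsilon$ has integral $O(\varepsilon\log(1/\varepsilon))$.

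Let $E$ be any partition with positive volumes and finite perimeter. By Theorem \ref{A} there is a standard partition $E^\varepsilon$ with $V_\varepsilon(E^\varepsilon)=V_\varepsilon(E)$ and $P_\varepsilon(E^\varepsilon)\leq P_\varepsilon(E)\leq P(E)$. In the Klein model, the $i$-th cell of $E^\varepsilon$ lies in
\[
\Big\{|y|\geq\lambda_{ij}\Big/\sqrt{1+\lambda_{ij}^2}\Big\}
\]
for every $j$. Since the volumes stay bounded away from zero, the $\lambda_{ij}$ stay bounded as $\varepsilon\downarrow0$. A subsequence of $E^\varepsilon$ therefore converges to a standard partition $E^0$. It satisfies $V(E^0)=V(E)$, and $P(E^0)\leq P(E)$ by lower semi-continuity. By Lemma \ref{inj}, $E^0$ is congruent to every standard partition with these volumes.\qed

\smallskip\noindent{\em Proof of Theorem \ref{C}.} For $w=e^{-\beta\ell}$ and $t=1$, condition (\ref{adm}) reads $2\beta(\ell+1)>m$ for $\ell>1$. This holds when $\beta\geq m/4$, which proves the first statement.

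Let $\beta\geq2n$ and $q\leq n+1$. On $\Hy^{n+2}$ consider
\[
\widetilde w:=-(nw+\ell w')=(\beta\ell-n)e^{-\beta\ell}.
\]
For this function $p=\beta-1/(\ell-n/\beta)$, so $2n-2\leq p\leq\beta$ and $0\leq\ell p'\leq4$. Hence
\[
(n+1)(1-\ell\varrho)^2\leq n+1<4\ell p.
\]
So $\widetilde w$ is admissible in dimension $n+2$, with $t=0$.

Extend a partition $E$ of $\Hy^n$ to a partition $\widetilde E$ of $\Hy^{n+2}$ by nearest-point projection. Let $\theta$ be the hyperbolic cosine of the distance to $\Hy^n$. Integration over the fibres turns the area density $\widetilde w$ into
\[
2\pi\int_1^\infty\theta^m\widetilde w(\ell\theta)\,d\theta=2\pi w(\ell).
\]
It turns the volume density $-\widetilde w'$ into $-2\pi\int_1^\infty\theta^n\widetilde w'(\ell\theta)\,d\theta=-2\pi w'(\ell)$. So extension multiplies volumes and perimeter by $2\pi$.

Moreover, $\widetilde E$ is standard if and only if $E$ is. Every standard partition of $\Hy^{n+2}$ into $q$ cells is a rotation of such an extension, because its vectors $c_{ij}$ span $q-1\leq n$ dimensions. The second statement now follows from Theorem \ref{A} in $\Hy^{n+2}$ and Lemma \ref{inj}.\qed

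\end{document}
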